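# The Crossing Number is Within a Polylogarithmic Factor of the Odd Crossing Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a graph that can be drawn with only $k$ pairs of edges crossing an odd number of times can also be drawn with $k(\log k)^{O(1)}$ crossings. The crossing number, pair crossing number and odd crossing number therefore agree up to a polylogarithmic factor on all graphs. The best published bounds are $O(k^2)$ for the odd crossing number and $O(k^{3/2})$ for the pair crossing number. The proof is algorithmic. It gives polylogarithmic approximations, with no additive error and no dependence on the degrees, for the crossing number with a prescribed rotation system and for the crossing number of cubic graphs with edge multiplicities. In addition, we determine the worst-case tradeoff between crossing number and local crossing number, answering a question of Urschel and Wellens.

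## 1. Introduction

The crossings of a drawing can be counted in several ways. The crossing number $cr(G)$ is the least number of crossings in a drawing of $G$. The local crossing number $lcr(G)$ minimizes the largest number of crossings on a single edge. The pair crossing number $pcr(G)$ minimizes the number of pairs of edges that cross, and the odd crossing number $ocr(G)$ minimizes the number of pairs that cross an odd number of times. See [20] for a survey. For any two such measures, one would like to know how far apart they can be and how well they can be approximated.

Urschel and Wellens [23] studied these questions for the local crossing number. They showed that it is NP-hard to approximate within $2-\epsilon$, a bound since raised to every constant [7]. They also showed that it cannot in general be nearly minimized together with the crossing number, and noted that for both parameters hardness results far outnumber algorithms.

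For the other two measures, $ocr(G)\le pcr(G)\le cr(G)$, and the Hanani–Tutte theorem says that the three vanish together. Pach and Tóth [15] asked whether they are always equal, and proved $cr(G)\le 2\,ocr(G)^2$. Equality fails for the odd crossing number [17], and to our knowledge no published result improves the order of this quadratic bound. For $k=pcr(G)$, the bound on $cr(G)$ was lowered by Valtr [24] and Tóth [22], then to $O(k^{3/2}\log^2k)$ by Matoušek [14] and to $O(k^{3/2})$ by Solé-Pi [21]. Kolman and Matoušek [12] proved $cr(G)=O\big(\log^3n\,(pcr(G)+\sum_v\deg(v)^2)\big)$, which is informative only when the pair crossing number is large.

The sum of squared degrees is also a long-standing obstacle for algorithms. Chuzhoy, Mahabadi and Tan [4] reduced the crossing number of low-degree graphs to a version with unbounded degrees in which the cyclic order of edges at each vertex is prescribed up to reversal. For that version, Chuzhoy and Tan [5] find a drawing with $2^{O((\log m)^{7/8}\log\log m)}(\mathrm{OPT}+m)$ crossings, where $m$ is the number of edges.

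### 1.1. Our Contributions

Our main result answers the question of Pach and Tóth up to a polylogarithmic factor.

**Theorem 1.** *There is an absolute constant $c$ such that every graph with $ocr(G)=k\ge1$ satisfies*
$$ocr(G)\le pcr(G)\le cr(G)\le c\,k\,(\log 2k)^c .$$

We obtain it from an algorithm for the following problem, which is NP-hard [18].

> **CROSSING NUMBER WITH ROTATION SYSTEM**
> **Input:** A multigraph $G$ and a clockwise order of the edges at each vertex.
> **Output:** A drawing of $G$ with these orders and as few crossings as possible.

The number of crossings produced by the algorithm is within a polylogarithmic factor of the number of oddly crossing pairs in any feasible drawing. In Section 4 we extend this guarantee to the version of [4, 5], and to cubic graphs with edge multiplicities. In Section 5 we answer the third question of [23] by a short separate argument.

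Several ingredients come from earlier work. Contracting edges while keeping track of rotations is the method of [16]. Bounding crossings through random paths is as in [12], the forest of Lemma 4 is the standard rounding of a flow to a confluent flow [3], and Lemma 7 is a variant of the well-linked decomposition [2, 19]. Our overall plan is closest to that of Chuzhoy and Tan [5]. They cut an instance along clusters that can be routed from both sides, and they separate clusters with small mean squared congestion from clusters with many crossings.

We add three things: a decomposition whose loss does not multiply from level to level, a form of their dichotomy that uses only parities and has no additive term, and a direct way of drawing the pieces.

## 2. Definitions

Graphs may have loops and parallel edges. Drawings are on the oriented sphere and have finitely many crossings, all transversal. A *rotation* at a vertex is a cyclic order of the edge-ends there, and a *rotation system* $\rho$ assigns one to each vertex. A drawing *has rotation system* $\rho$ if these are its clockwise orders. Contracting a non-loop edge splices the rotations at its ends in the usual way. Loops created by contracting edges are kept.

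Logarithms are base two. Throughout, $m$ is the number of edges of the input graph and $L=\log(2m)$. We write $A\lesssim B$ if $A\le cL^cB$ for an absolute constant $c$.

For disjoint vertex sets $U,U'$, let $e(U,U')$ be the number of edges between them. Let $E(U)$ be the set of edges inside $U$, let $\partial U$ be the set of edges leaving $U$, and let $\mathrm{vol}(U)$ be the sum of the degrees in $U$.

The set $U$ is *$\kappa$-linked* if any supplies $b:\partial U\to[-1,1]$ with sum zero, placed at the ends of these edges in $U$, can be balanced by a flow on $E(U)$ carrying at most $\kappa$ on each edge. Let $\pi(v)$ count the edges of $\partial U$ at $v$. By the max-flow min-cut theorem, $U$ is $\kappa$-linked exactly when
$$\min\{\pi(Z),\pi(U\setminus Z)\}\le\kappa\, e(Z,U\setminus Z)\qquad\text{for all }Z\subseteq U. \tag{1}$$
The set $U$ is a *$\phi$-expander* if (1) holds with $\pi=\deg$ and $\kappa=1/\phi$.

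We use four standard results. The algorithms in them run in polynomial time.

**(F1)** For given weights $\pi$, the ratio $e(Z,U\setminus Z)/\min\{\pi(Z),\pi(U\setminus Z)\}$ can be minimized within a factor $O(L)$ [13]. Consequently, there is $\phi=\Omega(L^{-2})$ such that any vertex set $Y$ can be partitioned into $\phi$-expanders with at most $\mathrm{vol}(Y)/20$ edges between parts [11]. We fix such a $\phi\le1$.

**(F2)** In a connected graph one can find a laminar family $\mathcal Z$ of height $O(L)$, containing the whole vertex set and all singletons, with the following property [1, 9, 19]. Any multicommodity demands, of which at most $|\partial Z|$ are separated by each $Z\in\mathcal Z$, can be routed with congestion $\lesssim1$.

**(F3)** Given a set of terminals, one can find a partition of the vertices with one terminal in each part, and a tree on the parts, such that each tree edge defines a minimum cut between the terminals at its two ends [8].

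**(F4)** In every drawing of $K_5$, the total number of crossings between non-adjacent edges is odd [10].

## 3. The Crossing Number is Within a Polylogarithmic Factor of the Odd Crossing Number

We begin by replacing drawings with linear algebra over $\mathbb F_2$. Let $H$ be a graph with a rotation system. A *cycle* is an edge set with all degrees even, regarded as a vector in $\mathbb F_2^{E(H)}$. For a rotation $\sigma$, read from any starting point as a linear order on edge-ends, put
$$I_\sigma(z,z')=\sum_{h<h'}z(h)z'(h').$$
If $z$ and $z'$ each have an even number of ends in $\sigma$, the starting point does not matter. If, in addition, the vertex has no loops, the reversed rotation $\bar\sigma$ satisfies
$$I_\sigma(z,z')+I_{\bar\sigma}(z,z')=\sum_{e\in\sigma}z(e)z'(e). \tag{2}$$
For cycles $z,z'$ of $H$, define
$$I(z,z')=\sum_vI_{\rho(v)}(z,z')+\sum_ez(e)z'(e).$$

A *parity matrix* for $H$ is a symmetric $E(H)\times E(H)$ matrix $M$ over $\mathbb F_2$, with zero diagonal, such that $M(z,z'):=z^TMz'$ equals $I(z,z')$ for all cycles. Its *weight* $|M|$ is the number of unordered pairs with entry one, and $M[E']$ is its restriction to an edge set $E'$. Let $\omega(H)$ be the least weight of a parity matrix. In inequalities, elements of $\mathbb F_2$ are read as the numbers $0$ and $1$.

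**Theorem 2.** *There is a randomized polynomial-time algorithm that, given a graph $G$ with $m$ edges and a rotation system $\rho$, outputs a drawing with rotation system $\rho$ whose expected number of crossings is $\lesssim\omega(G)$.*

The proof has three steps. First, we show that certain "path-like" graphs can be drawn well around a random spanning tree. Second, we cut an arbitrary graph into path-like pieces, along cuts that are linked on both sides. Third, we order the edges of each cut so that the pieces have parity matrices of small total weight.

**Lemma 3.** *Let $H$ have rotation system $\rho$.*

1. *In any drawing with rotation system $\rho$, the parities of the numbers of crossings between distinct edges form a parity matrix.*
2. *Contracting a non-loop edge preserves $I$, under the natural bijection between cycles.*
3. *For every spanning tree $T$, there is a drawing of $H$ with rotation system $\rho$ and exactly $\omega(H/T)$ crossings.*

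*Proof.* (1) Draw $z'$ slightly to one side of each of its edges. In a small disc around each vertex, pair the ends of $z$ by chords, and do the same for $z'$. The number of crossings between the two sets of chords has the parity of the number of pairs in which an end of $z$ precedes an end of $z'$. For an edge in both cycles, the copy in $z$ comes first at exactly one of its two ends. So the crossings between $z$ and $z'$ have parity $I(z,z')$ inside the discs and $M(z,z')$ outside. Two systems of closed curves on the sphere cross an even number of times.

(2) To contract $e=uv$, put $e$ last at $u$ and first at $v$. The terms of $I$ involving $e$ sum to $3z(e)z'(e)$. After contraction they are replaced by the pairs with one end from $u$ and one from $v$, which sum to $z(e)z'(e)$.

(3) Draw $T$ without crossings, and draw the other edges as chords of the disc outside a neighborhood of $T$. Two chords $e,e'$ cross once if their ends alternate around $T$, and otherwise not at all. In $H/T$ every edge is a cycle, and $I(e,e')=1$ exactly when the ends alternate. ∎

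We will contract forests repeatedly. Let $F$ be a forest with one root in each component. Let $P_v$ be the path from $v$ to its root, taken to be empty if $v$ is not in $F$. Let $E'$ be a set of edges outside $F$, and put $\hat e=e+P_u+P_v$ for $e=uv\in E'$.

A cycle $z$ of $(F\cup E')/F$ corresponds to the cycle $\sum_{e\in z}\hat e$ of $H$. So if $M$ is a parity matrix for $H$, then
$$M'(e,e')=M(\hat e,\hat e') \tag{3}$$
is one for $(F\cup E')/F$. Suppose each non-root $v$ of $F$ has at most $\pi(v)$ ends of edges of $E'$, and define the *load* $\ell(a)=\sum_{v:\,a\in P_v}\pi(v)$. Expanding (3) term by term gives
$$|M'|\le|M[E']|+\sum_{a\in F,\,b\in E'}M(a,b)\,\ell(a)+\sum_{u,v}\pi(u)\pi(v)M(P_u,P_v). \tag{4}$$

The last sum is the difficult one, because $P_u$ and $P_v$ are not independent. However, their common part cancels modulo two.

**Lemma 4.** *Suppose a flow $f$ sends $\pi(v)\ge0$ units from each vertex $v$ to a set of roots. One can sample a forest with these roots, using only edges that carry flow and containing every $v$ with $\pi(v)>0$, such that $\mathbb E\,\ell(a)\le|f(a)|$ for all $a$. Moreover, for every symmetric $M$ with zero diagonal,*
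$$\mathbb E\sum_{u,v}\pi(u)\pi(v)M(P_u,P_v)\le2\sum_{a,b}M(a,b)\,|f(a)|\,|f(b)| .$$

*Proof.* By decreasing $f$, assume that it is acyclic and that no flow leaves a root. Each vertex with outgoing flow independently chooses one outgoing edge, with probability proportional to its flow. Then $P_v$ is a Markov chain started at $v$. Put $q_v(a)=\Pr[a\in P_v]$. Induction along the flow gives $\sum_v\pi(v)q_v(a)=|f(a)|$.

Write $P_u=A+J$ and $P_v=A'+J$, where $J$ is the common final segment, possibly empty. Since $M(J,J)=0$,
$$M(P_u,P_v)=M(A,P_v)+M(J,A').$$
Given $P_v$, the segment $A$ is distributed as an independent copy of $P_u$, stopped when it meets $P_v$. Hence $\Pr[a\in A,\ b\in P_v]\le q_u(a)q_v(b)$. Exchanging the roles of $u$ and $v$ gives the same bound for $\Pr[a\in J,\ b\in A']$. Now sum over $u,v,a,b$. ∎

A flow into a root of small degree has large congestion, so the root must be chosen with care. We take it to be a point where two random paths meet. If random paths rarely meet, then every parity matrix is heavy and a trivial bound suffices.

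**Lemma 5.** *Suppose $H[U]$ is connected and (1) holds for nonzero weights $\pi\ge0$ with $\kappa\lesssim1$. Without using the rotation system, one can sample a rooted tree in $H[U]$ containing the support of $\pi$ such that*

1. *$\mathbb E\,\ell(a)\lesssim1$ for every edge $a$, and*
2. *$\mathbb E\sum_{u,v}\pi(u)\pi(v)M(P_u,P_v)\lesssim|M[E(U)]|$ for every parity matrix $M$ of $H$.*

*Proof.* Assume $|U|\ge2$, let $W=\pi(U)$, and take all boundaries in $H[U]$.

*Flows.* Take $\mathcal Z$ from (F2), and write $Z^+$ for the parent of $Z$. We define a distribution $\mu_Z$ on each $Z\in\mathcal Z$. For a singleton it is the point mass. Otherwise, choose a child $Y$ with probability proportional to $|\partial Y|$, and take the end in $Y$ of a uniform edge of $\partial Y$. Let $w_Z\ge|\partial Z|$ be the sum of $|\partial Y|$ over the children. Then $\mu_Z(X)\le|\partial X|/w_Z$ for every $X\in\mathcal Z$ with $X\subsetneq Z$.

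For each $Z\ne U$, demand $|\partial Z|$ units between pairs distributed as $\mu_Z\times\mu_{Z^+}$. The demand separated by $X\in\mathcal Z$ is at most
$$\sum_{Z\supseteq X}|\partial Z|\,\mu_Z(X)+\sum_{Z\supsetneq X}w_Z\,\mu_Z(X)=O(L)\,|\partial X| .$$
So there are unit flows $g_Z$ from $\mu_Z$ to $\mu_{Z^+}$ with
$$\sum_Z|\partial Z|\,|g_Z(a)|\lesssim1\qquad\text{for every }a. \tag{5}$$

Let $Z_*$ be the smallest member of $\mathcal Z$ with $\pi(Z_*)>W/2$. Put $\tilde Z=U\setminus Z$ if $Z\supseteq Z_*$, and $\tilde Z=Z$ otherwise. Then $\pi(\tilde Z)\le W/2$, so $\pi(\tilde Z)\lesssim|\partial Z|$ by (1).

Following the tree $\mathcal Z$ from $\{v\}$ to $Z_*$ gives a unit flow $h_v=\sum_{Z:\,v\in\tilde Z}\pm g_Z$ from $v$ to $\mu_{Z_*}$, with $O(L)$ terms. By (5), $\sum_v\pi(v)|h_v(a)|\lesssim1$. For any $r\in U$, the flow
$$f_r=\sum_v\pi(v)h_v-Wh_r$$
sends $\pi$ to $r$. We choose $r$ at random and apply Lemma 4 to $f_r$.

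By a *random path* we mean the following. Choose $u,v$ independently from $\pi/W$, and choose a $u$–$v$ path from a path decomposition of $h_u-h_v$, a single vertex if $u=v$. A random path uses a given edge with probability $\lesssim1/W$. To meet $\tilde Z$ it must start there or use $\partial Z$, so it meets $\tilde Z$ with probability $\lesssim|\partial Z|/W$. Let $q$ be the probability that two independent random paths share a vertex. This can be computed in polynomial time.

*Case 1: $q\ge1/30$.* Condition two random paths to meet, and let $r$ be any common vertex. Then $\Pr[r\in\tilde Z]\lesssim(|\partial Z|/W)^2$. By Cauchy–Schwarz and (5),
$$\mathbb E\,(Wh_r(a))^2\le O(L)\sum_Z\Pr[r\in\tilde Z]\,W^2g_Z(a)^2\lesssim\sum_Z\big(|\partial Z|\,g_Z(a)\big)^2\lesssim1 .$$
Thus $\mathbb Ef_r(a)^2\lesssim1$ for all $a$, and so $\mathbb E\,|f_r(a)f_r(b)|\lesssim1$ for all $a,b$. Both claims follow from Lemma 4.

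*Case 2: $q<1/30$.* Choose $r$ from $\pi/W$. Then $\mathbb E|f_r(a)|\lesssim1$, which gives the first claim. The sum in the second claim is at most $W^2$, so it suffices to show $W^2\lesssim|M[E(U)]|$.

Choose $v_1,\dots,v_5$ independently from $\pi/W$, and join each pair by a path $P_{ij}$ as above. For each of the 15 pairs of disjoint index pairs, $P_{ij}$ and $P_{kl}$ are independent random paths. So with probability at least $1/2$, all 15 pairs of paths are vertex-disjoint.

Let $\Sigma$ be the sum in $\mathbb F_2$ of the 15 values $M(P_{ij},P_{kl})$. Expanding in terms of the cycles $t_{ij}=P_{5i}+P_{ij}+P_{j5}$ gives
$$\Sigma=M(t_{12},t_{34})+M(t_{13},t_{24})+M(t_{14},t_{23}).$$
Hence $\Sigma$ is the same for all parity matrices, and we may evaluate it on one that comes from a drawing. When the 15 pairs are disjoint, drawing $K_5$ along the paths and applying (F4) gives $\Sigma=1$. Therefore
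$$1/2\le15\Pr[M(P_{12},P_{34})=1]\lesssim|M[E(U)]|/W^2 . \qquad∎$$

We can now describe the pieces. A connected loopless graph $H$ is *path-like* if it comes with the following structure. There are disjoint $\phi$-expanders $T_0,\dots,T_k$. Let $H'$ be obtained by identifying each $T_i$ to a *terminal* $s_i$. There is a partition $V_0,\dots,V_k$ of $V(H')$ and there are sets $U_i$, with $s_i\in U_i\subseteq V_i$, such that

**(P1)** $\mathrm{vol}(Y)\le20|\partial Y|$ whenever $Y$ contains no terminal;

**(P2)** $|\partial Y|\lesssim e(Y,U_i\setminus Y)$ whenever $Y\subseteq U_i\setminus\{s_i\}$;

**(P3)** the cut $K_i=\partial(V_0\cup\dots\cup V_{i-1})$ satisfies $|K_i|\lesssim e(U_{i-1},U_i)$ for $1\le i\le k$.

**Lemma 6.** *If $H$ is path-like, then without using the rotation system one can sample a spanning tree $T$ with $\mathbb E\,\omega(H/T)\lesssim\omega(H)$.*

*Proof.* We contract $T$ in four rounds, each of which multiplies $\omega$ by $\lesssim1$ in expectation. In each round, $M$ is a lightest parity matrix of the current graph.

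First, apply Lemma 5 independently to each $T_i$, with $\pi=\deg$, and contract the resulting trees. In the last sum of (4), pairs $u,v$ in the same $T_i$ are bounded by the second claim of the lemma. The other terms are bounded by the first claim and independence.

Second, by (P1) and (P2), every $Y\subseteq U_i\setminus\{s_i\}$ has $\mathrm{vol}(Y)\lesssim e(Y,U_i\setminus Y)$. So the vertices of $U_i$ can send their degrees to $s_i$ inside $U_i$ with congestion $\lesssim1$. Contract each $U_i$ along the forest of Lemma 4, and apply (4).

Third, for each $i\ge1$, independently choose a uniform edge $a_i$ between $U_{i-1}$ and $U_i$, and contract it. The cut $K_i$ contains no other chosen edge, and every cycle has $z(a_i)=\sum_{e\in K_i\setminus\{a_i\}}z(e)$. Substituting these identities into $M$ gives a parity matrix of weight at most $\sum_{a,b}M(a,b)n_an_b$. Here $n_a=|K_i|$ if $a=a_i$, and $n_a=1$ if $a$ is not chosen.

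By (P3), $\mathbb E\,n_a\lesssim1$. For $a\ne b$, either $n_a$ and $n_b$ are independent, or at most one of $a,b$ is chosen and $n_an_b\le n_a+n_b$. In both cases $\mathbb E\,n_an_b\lesssim1$.

Fourth, all terminals now lie in one vertex. By (P1), the other vertices can send their degrees to it with congestion at most $20$. Lemma 4 and (4) complete the proof. ∎

We turn to the decomposition. From now on $G=(V,E)$ is connected and loopless.

**Lemma 7.** *There is $\kappa_0=O(L^2)$, $\kappa_0\ge1$, with the following property. Suppose $\emptyset\ne S\subsetneq V$ and $V\setminus S$ is $\kappa$-linked, with $\kappa\ge1$. Then one can partition $S$ into $\kappa_0$-linked sets with $\kappa$-linked complements, so that at most $|\partial S|/2$ edges join different parts.*

*Proof.* Put $\delta=1/L$, and start with the single part $S$. Suppose (F1) finds a bipartition of a part $X$ that divides $\partial X$ into $B_1,B_2$ and cuts fewer than $\frac{\delta}{32}\min\{|B_1|,|B_2|\}$ edges.

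Attach $B_1$ to a source and $B_2$ to a sink, and split $X$ into $X_1,X_2$ along a minimum source–sink cut. Let $t_i$ count the edges of $\partial X$ at $X_i$, and let $\mu=e(X_1,X_2)$. The minimum cut is no larger than the one we found. So each $t_i$ is at least half of $|B_i|$, and $\mu\le\frac{\delta}{16}\min\{t_1,t_2\}$.

A maximum flow joins the $\mu$ new edges to distinct edges of $\partial X$ by edge-disjoint paths in $X_2$. Supplies on $\partial X_1$ can be moved along these paths and then balanced outside $X$. So $V\setminus X_1$ is $\kappa$-linked, and likewise $V\setminus X_2$. When no such bipartition is found, every part is $O(L^2)$-linked.

To count edges, let $h(t)=t^{1+\delta}$ and assume $t_1\le t_2$. Then
$$h(t_1+t_2)-h(t_1)-h(t_2)\ge t_1(2^\delta-1)\ge\delta t_1/2\ge8\mu .$$
Also $h'\le4$ on $[0,m]$. Hence $\sum_Xh(|\partial X|)$ never increases, and at the end $\sum_X|\partial X|\le h(|\partial S|)\le2|\partial S|$. ∎

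The point of the next lemma is that the linkedness of complements worsens only by a factor $1+1/L$. It can therefore be applied to depth $L$.

**Lemma 8.** *Let $C\subsetneq V$ with $|C|\ge2$, and suppose $V\setminus C$ is $\kappa$-linked, with $\kappa\ge3\kappa_0/\phi$. In polynomial time one can partition $C$ into parts of size at most $|C|/2$ such that*

1. *each part with more than one vertex is $\kappa_0$-linked and has a $(1+1/L)\kappa$-linked complement, and*
2. *the graph $H$ obtained by identifying each part to a vertex, identifying $V\setminus C$ to a vertex $p$, and deleting loops, is path-like.*

*Proof.* Start with singletons. Given a partition with the required sizes and the first property, we either show that $H$ is path-like or find another such partition for which $H$ has fewer edges.

*Terminals.* Put $T_0=\{p\}$. By a minimum cut computation, look for a set $Y\subseteq V(H)$ that avoids the $T_i$ chosen so far and has $\mathrm{vol}(Y)>20|\partial Y|$. If there is one, partition it by (F1). The boundaries of the parts have total size less than $\mathrm{vol}(Y)/5$. So some part $T$ has $\mathrm{vol}(T)>5|\partial T|$, that is,
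$$|E(T)|>2|\partial T| . \tag{6}$$
Add $T$ to the list and repeat. At the end we have $T_0,\dots,T_k$ and a graph $H'$ satisfying (P1).

*Merging.* Call $X\subseteq V(H')\setminus\{p\}$ *mergeable* if

- it contains a terminal $s_i$ with $|\partial X|\le2|\partial T_i|$;
- the corresponding set $S\subseteq C$ has $|S|\le|C|/2$; and
- any supplies $\partial X\to[-1,1]$ with sum zero can be balanced in $H'-X$, with at most $3$ on every edge and at most $1+1/L$ on edges at $p$.

Such a flow extends to $G-S$. Extending it through the expanders and then through the parts gives congestion at most $3\kappa_0/\phi$. Extending it through $V\setminus C$ gives congestion at most $(1+1/L)\kappa$, on a disjoint set of edges. So $V\setminus S$ is $(1+1/L)\kappa$-linked.

Repartition $S$ by Lemma 7. By (6), $H$ loses more than $|\partial S|$ edges, and it gains at most $|\partial S|/2$. We may therefore assume that none of the sets examined below is mergeable.

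*The sets $V_i$.* Apply (F3) to the terminals of $H'$, and root the tree at $p$. Each side of a minimum cut between two vertices is $1$-linked, since the cut edges have edge-disjoint paths to one vertex on that side.

The side of a tree edge away from $p$ thus satisfies the first and third conditions above. So it represents more than $|C|/2$ vertices. No two such sides can be disjoint, and hence the tree is a path starting at $p$. Number the parts $V_0,\dots,V_k$ and the terminals along this path. If $k\ge1$, then $V_k$ represents more than $|C|/2$ vertices.

*The sets $U_i$.* Put $U_0=V_0$ and $U_k=V_k$. For these, (P2) follows from the minimality of $K_1$ and $K_k$, and is trivial if $k=0$.

Fix $0<i<k$, and let
$$\eta=\frac1{15L},\qquad A=V_0\cup\dots\cup V_{i-1},\qquad B=V_{i+1}\cup\dots\cup V_k .$$
By a minimum cut computation, choose $Z\subseteq V_i\setminus\{s_i\}$ maximizing $\eta\,e(Z,A\cup B)-e(Z,V_i\setminus Z)$. Put $U_i=V_i\setminus Z$.

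For $Y\subseteq U_i\setminus\{s_i\}$, comparing $Z$ with $Z\cup Y$ gives
$$\eta\,e(Y,A\cup B)+e(Y,Z)\le e(Y,U_i\setminus Y),$$
which implies (P2). For $Y\subseteq Z$, comparing $Z$ with $Z\setminus Y$ gives
$$e(Y,U_i)\le\eta\,e(Y,A\cup B)+e(Y,Z\setminus Y). \tag{7}$$

It remains to prove (P3). Write $c=e(Z,U_i)$, $d=e(A,U_i)$ and $d'=e(B,U_i)$. Let $\mu$ be the largest number of edge-disjoint paths from $A$ to $B$ with interior in $Z$.

By Menger's theorem, there is a partition $Z=Z_A\cup Z_B$ with $e(A\cup Z_A,B\cup Z_B)=\mu$. The set $A\cup Z_A$ separates $s_{i-1}$ from $s_i$, and $B\cup Z_B$ separates $s_{i+1}$ from $s_i$. Hence $|K_i|-d$ and $|K_{i+1}|-d'$ are both at most $\mu+c$.

Taking $Y=Z$ in (7) gives $c\le\eta\,e(Z,A\cup B)\le2\eta(\mu+c)$, so $c\le4\eta\mu$. Thus
$$|K_i|-d\le(1+4\eta)\mu,\qquad|K_{i+1}|-d'\le(1+4\eta)\mu. \tag{8}$$

We claim that $\min\{d,d'\}>(1+10\eta)\mu$, since otherwise $U_i$ is mergeable. The first condition holds because $|\partial U_i|=d+d'+c\le|K_i|+|K_{i+1}|\le2|\partial T_i|$. The second holds because $U_i$ avoids $V_k$. For the third, take any supplies on $\partial U_i$ with sum zero and route them as follows.

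- By (7), the supplies entering $Z$ can be moved into $A\cup B$, with at most $1$ on each edge inside $Z$ and at most $\eta$ on each edge from $Z$ to $A\cup B$.
- The net supply in $A$ now has absolute value at most $\min\{d,d'\}+c\le(1+14\eta)\mu$. Send it to $B$ evenly along the $\mu$ paths.
- Each edge of $\partial A$ or $\partial B$ now delivers at most $1+15\eta=1+1/L$ in absolute value. Balance these amounts inside $A$ and inside $B$, which are $1$-linked.

No edge carries more than $3$, and $p\in A$. This proves the claim.

Since $1+10\eta\ge(1+\eta)(1+4\eta)$, the claim and (8) show that at most a $1/(2+\eta)$ fraction of the edges of $K_i$ have no end in $U_i$. The same holds for $K_{i+1}$. Every edge of $K_1$ has an end in $U_0$, and every edge of $K_k$ has an end in $U_k$. Therefore $e(U_{i-1},U_i)\ge\frac{\eta}{2+\eta}|K_i|$ for all $1\le i\le k$, which is (P3). ∎

We now assemble the drawing.

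*Proof of Theorem 2.* Components can be drawn separately. By Lemma 3, subdividing an edge does not increase $\omega$. So we may assume that $G$ is connected and loopless, with at least three vertices.

*The pieces.* Fix a vertex $v_0$ and let $C_0=V\setminus\{v_0\}$. Apply Lemma 8 to $C_0$ with $\kappa=3\kappa_0/\phi$, and recursively to every part with more than one vertex. Call all these sets *clusters*. The depth is at most $L$, and $(1+1/L)^L<3$. So every cluster other than $C_0$, and the complement of every cluster, is $\kappa$-linked for some $\kappa\lesssim1$. Let $H_C$ be the path-like graph of the cluster $C$.

For each cluster $C\ne C_0$, sample an *inner tree* in $C$ by Lemma 5, with $\pi$ counting the edges of $\partial C$. Contracting this tree and deleting the rest of $E(C)$ defines a rotation $\sigma_C$ on $\partial C$. Give $H_C$ the following rotations:

- $\rho(v)$ at each singleton part $\{v\}$;
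- $\sigma_S$ at each child cluster $S$;
- $\bar\sigma_C$ at $p$, or $\rho(v_0)$ if $C=C_0$.

Draw each $H_C$ using Lemma 6 and Lemma 3(3).

For each child cluster $S$ of $C$, remove a small disc around $S$ in the drawing of $H_C$, and one around $p$ in the drawing of $H_S$. The two rotations are opposite, so the spheres can be glued along the holes, matching the edges and the orientations. Doing this for all clusters gives a drawing of $G$ with rotation system $\rho$ and no new crossings. By Lemma 6, it remains to prove
$$\sum_C\mathbb E\,\omega(H_C)\lesssim\omega(G).$$

*The parity matrices.* Let $M$ be a lightest parity matrix for $G$. Let $X(C)$ be the number of pairs $\{a,b\}$ with $M(a,b)=1$ in which $a$ or $b$ has an end in $C$. Each vertex lies in $O(L)$ clusters, so $\sum_CX(C)\lesssim|M|$. We show that $\mathbb E\,\omega(H_C)\lesssim X(C)$.

Let $C\ne C_0$. For the analysis only, sample an independent *outer tree* in $V\setminus C$ by Lemma 5, and let $\sigma'$ be the rotation it defines on $\partial C$. We apply (3) twice.

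- Contract the outer tree and the inner trees of the children of $C$, with $E'=E(H_C)$. This gives a parity matrix $M_1$ for $H_C$, except that the rotation at $p$ is $\sigma'$.
- Contract the outer tree and the inner tree of $C$, with $E'=\partial C$. This gives a parity matrix $M_2$ for the two-vertex graph with rotations $\sigma_C$ and $\sigma'$. By (2), $M_2$ agrees with $I_{\bar\sigma_C}+I_{\sigma'}$ on even subsets of $\partial C$.

Hence $M_1+M_2$ is a parity matrix for $H_C$ with the correct rotation $\bar\sigma_C$ at $p$.

Expand both matrices as in (4). The terms $M(P_u,P_v)$ with both paths in the outer tree are identical in $M_1$ and $M_2$, so they cancel. Terms with both paths in the inner tree of a cluster $S\subseteq C$ have expected total $\lesssim|M[E(S)]|$, by the second claim of Lemma 5. Since the children of $C$ are disjoint, these sum to $\lesssim X(C)$.

Every other term involves only pairs counted by $X(C)$, and either at most one tree or two independent trees. By the first claim of Lemma 5, these terms also have expected total $\lesssim X(C)$.

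For $C_0$ the outer tree is the single vertex $v_0$, and $M_1$ alone suffices. ∎

To obtain the main theorem, we must replace $\log m$ by $\log k$.

*Proof of Theorem 1.* Take a drawing with $k$ oddly crossing pairs. Call an edge *even* if it crosses every other edge an even number of times. All but at most $2k$ edges are even. Pelsmajer, Schaefer and Štefankovič [16] proved that any drawing in the plane can be changed so that its even edges have no crossings and no new pair of edges crosses oddly. Make this change.

Remove a thin neighborhood of all vertices and even edges. What remains is a disjoint union of spheres with holes, and each remaining edge runs between holes in one of them. Shrink each hole to a vertex. We obtain drawn graphs with at most $2k$ edges and at most $k$ oddly crossing pairs in total.

By Lemma 3(1) and Theorem 2, these graphs can be redrawn with the same rotation systems and at most $c\,k(\log2k)^c$ crossings in total. Since the rotations are unchanged, the holes can be reopened and the neighborhood put back. ∎

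## 4. Approximating the crossing number

The algorithm of Theorem 2 is not given a parity matrix. By Lemma 3(1), it is therefore a randomized $(\log m)^{O(1)}$-approximation for CROSSING NUMBER WITH ROTATION SYSTEM. Its clusters and trees do not depend on $\rho$, so we can also optimize over some of the rotations.

A *flexible rotation* at $v$ is a plane tree, with no nodes of degree two, whose leaves are the edge-ends at $v$. A rotation is *admissible* if it is the order of the leaves after the rotations at some subset of the internal nodes have been reversed.

**Theorem 9.** *Given a flexible rotation at every vertex, the least number of crossings in a drawing with admissible rotations can be approximated within $(\log m)^{O(1)}$ in randomized polynomial time.*

*Proof.* Introduce one Boolean variable for each internal node, recording whether it is reversed. Sample the clusters and trees of Theorem 2. Each assignment then determines a drawing of $G$.

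In the spanning tree of $H_C$, replace each child cluster by its inner tree. If $C\ne C_0$, replace $p$ by the mirror image of the inner tree of $C$. Then replace each vertex of $G$ by its plane tree.

Two chords of $H_C$ cross exactly when their four ends alternate around the resulting tree. The subtree joining these ends has one node of degree four or two nodes of degree three. In the first case, reversals do not affect alternation. In the second, alternation is either fixed or determined by the sum of the two variables.

The number of crossings is thus a nonnegative constant plus the number of violated equations in a system with two variables per equation over $\mathbb F_2$. This can be minimized within a factor $O(\log m)$ [6]. Theorem 2, applied to an optimal admissible rotation system, bounds the expected minimum. ∎

**Corollary 10.** *There are randomized polynomial-time $(\log m)^{O(1)}$-approximations for the crossing number when rotations are prescribed up to reversal, and for the ordinary crossing number of loopless multigraphs in which each vertex has at most three distinct neighbors.*

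*Proof.* For the first problem, use stars. For the second, some optimal drawing has each class of parallel edges drawn side by side, in an order we may fix in advance. At each vertex, use one node for each class and join these nodes to a center, suppressing nodes of degree two. ∎

The reduction of [4, Theorem 1.3] turns an $\alpha$-approximation for the first problem into an $\alpha\cdot\mathrm{poly}(\Delta\log n)$-approximation for the crossing number of graphs of maximum degree $\Delta$. So the ratio $\mathrm{poly}(\Delta\log n)$ also follows.

## 5. Crossing number vs local crossing number

For a non-planar simple graph $G$, Urschel and Wellens [23] define
$$r(G)=\min_D\frac{cr(D)}{cr(G)}\,\frac{lcr(D)}{lcr(G)},$$
where $D$ ranges over the drawings of $G$. They show that its maximum over graphs of order $n$ is $\Omega(n^{1/2})$ and $O(n)$, and ask for the true order. Their lower bound is sharp.

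**Theorem 11.** *Every non-planar simple graph of order $n$ has $r(G)\le\frac32\sqrt{3n}$.*

*Proof.* Write $x=cr(G)$ and $k=lcr(G)$. In a drawing with $x$ crossings no two edges cross twice, so $r(G)\le\min\{x,m\}/k$. A $k$-planar drawing has at most $mk/2$ crossings, so $r(G)\le mk/(2x)$. Multiplying,
$$r(G)^2\le\min\Big\{\frac m2,\ \frac{m^2}{2x}\Big\}.$$
If $m\le9n/2$, the first term is at most $9n/4$. Otherwise, the crossing lemma, in the form used in [23], gives $x\ge\frac4{243}m^3/n^2$. The second term is then at most $243n^2/(8m)\le27n/4$. ∎

## 6. Concluding Remarks and Open Questions

We have shown that counting crossings, crossing pairs, or oddly crossing pairs gives the same parameter up to a polylogarithmic factor. We made no attempt to optimize the exponent. Our proof needs a rotation system, and it counts odd crossings between adjacent edges. It therefore does not give an approximation algorithm for arbitrary graphs, and it does not cover the independent odd crossing number.

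**Question 1:** What is the least exponent $c$ for which Theorem 1 holds?

**Question 2:** Does Theorem 1 remain true if only non-adjacent pairs of edges are counted?

**Question 3:** Can one efficiently choose flexible rotations for an arbitrary graph while increasing its crossing number by only a polylogarithmic factor? By Theorem 9, this would give a polylogarithmic approximation for all graphs.
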